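\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\riem}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\N}{\mathcal N}
\newcommand{\Len}{\mathcal L}
\newcommand{\TT}{\mathsf T}
\newcommand{\ee}{\mathsf e}
\newcommand{\eps}{\varepsilon}

\title[Diameter bounds in 4d Ricci flows]{Diameter bounds in 4d Ricci flows with cylindrical and conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

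\begin{document}

\begin{abstract}
We prove that the diameter of a compact four dimensional Ricci flow stays bounded up to a finite singular time, provided its singularities are modelled on round cylinders or on smooth compact or asymptotically conical shrinking solitons. Nothing is assumed about the blow-up rate of the curvature, and the singularities may be degenerate and non-isolated. The main case is the bubble-sheet $\R^2\times\Sp^2$, for which Topping's integral criterion fails. We treat it by continuing the metric holomorphically in the two flat directions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g(t)$, $t\in[0,T)$, $T<\infty$, solve the Ricci flow equation $\partial_tg=-2\ric$ on a compact connected manifold $M$. Perelman \cite[Section 13.2]{P} expected that in dimension three the regions which pinch off at time $T$ have finite length. Gianniotis \cite{G} proved that the diameter stays bounded for three dimensional Type I flows, and conjectured a diameter bound in every dimension. Fang--Li \cite{FL2} then removed the Type I assumption in dimension three, and Li \cite{Li} treated flows through singularities and flows with positive isotropic curvature.

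In all these results the singularity models have at most one Euclidean direction. In dimension four there is a model with two, the bubble-sheet $\R^2\times\Sp^2$. Our main theorem covers it, with no assumption on the blow-up rate. Singular points, tangent flows and the density $\Theta$ are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $(M,g(t))_{t\in[0,T)}$, $T<\infty$, be a smooth Ricci flow on a compact connected four-manifold. Suppose that each singular point $p$ at time $T$ satisfies one of the following.
\begin{enumerate}
\item[(a)] Some tangent flow at $p$ is the round bubble-sheet $\R^2\times\Sp^2$.
\item[(b)] $\Theta(p)>2/e$. This holds if some tangent flow is the round $\R\times\Sp^3$ or $\Sp^4$.
\item[(c)] Every tangent flow at $p$ is a smooth shrinking soliton which is compact or asymptotically conical.
\end{enumerate}
Then $\sup_{t\in[0,T)}\diam_{g(t)}(M)<\infty$.
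\end{theorem}

By \cite{CMZ,LYZ} it is enough to check (c) for one tangent flow. The theorem contains the three dimensional result of \cite{G,FL2}. Indeed, a closed three-manifold has a finite cover with torsion-free fundamental group, and the product of this cover with a circle has only singularities of types (a) and (b).

Theorem \ref{thm:main} does not settle the conjecture completely, even in dimension four. It says nothing about quotients of non-compact cylinders, orbifold solitons, or solitons with a bubble-sheet end such as that of \cite{BCCD}. The proof is local, however. It shows that in an arbitrary four dimensional flow, unbounded length can only accumulate at a point satisfying none of (a), (b), (c).

\subsection{Discussion of the problem}
Topping \cite{To} bounded the diameter by $\int\scal^{(n-1)/2}$. In dimension three this is the $L^1$ norm of the curvature, which is what \cite{G,FL2} estimate. The situation for mean curvature flow is similar, see \cite{GH,Du}. In dimension four the $L^1$ norm is still bounded \cite{FL2}, but $\int\scal^{3/2}$ blows up already on $\Sp^2\times T^2$.

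The following heuristic picture shows what has to be excluded. Near a bubble-sheet the manifold is a family of small spheres over a planar domain, and the sphere over $z$ dies at some time $U(z)$. In a Type II flow the boundary of the surviving region $\{U>t\}$ can move across the domain without causing a singularity. The $L^1$ bound controls the area of this region but not its shape. If $U$ oscillated faster and faster, the region could become an arbitrarily long spiral while the flow stayed close to the bubble-sheet at all the larger scales. The relevant variation of $U$ may be smaller than any power of the scale, so we need a form of strong unique continuation.

\subsection{Discussion of the proof}
We bound the measure of the range of an arbitrary $1$-Lipschitz function. This quantity is subadditive, and for the whole manifold it equals the diameter.

In Section \ref{sec:charts} we construct charts in which the metric is holomorphic in the flat variables. We use Angenent's parameter trick \cite{An} and a local harmonic map gauge, as in \cite{BK,BL}, modified so that the conformal modes of the sphere decay. The only growing mode is then a scalar function $w$, which plays the role of $(U-T)/(T-t)$.

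In Section \ref{sec:order} we show that at a bubble-sheet singularity either $w$ has finite order, or a whole disc of spheres collapses at time $T$. A dichotomy of this kind is classical for the semilinear heat equation \cite{Ve}. Here the non-symmetric modes may dominate $w$, and we remove their effect by a truncated Lyapunov--Perron iteration.

In Section \ref{sec:length} we estimate length in charts of finite order by induction on the order. The scheme follows the study of nodal and critical sets in \cite{DF,NV}. The delicate case is a long ridge on which $w$ is quadratic, since the errors then need not decay geometrically. We control it with the Riccati equation for the Hessian, familiar from \cite{FiL,Ve,BL}. Section \ref{sec:proof} completes the proof by an induction on entropy in the style of \cite{CN}.

\section{Preliminaries}\label{sec:prelim}

We fix the flow of Theorem \ref{thm:main}. A \emph{final time} $t_*\in[T/2,T)$ will be given, and we write $\tau=t_*-t$. Constants may depend on the flow, but never on $t_*$.

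\subsection{Conjugate heat flows}
For $q\in M$ let $\nu^q_t$ be the conjugate heat kernel measures based at $(q,t_*)$, and let $\N_q(\tau)$ be the pointed Nash entropy. Let $W^t$ be the $1$-Wasserstein distance of $g(t)$. In the spirit of \cite{G,FL1}, put
\[
\rho(q,q')=\inf\{r>0:\ W^{t_*-r^2}(\nu^q,\nu^{q'})\le r\},
\]
truncated at $\sqrt T/2$. We use the following results of Bamler \cite[Sections 2, 3, 5, 9]{Ba1}.
\begin{enumerate}
\item[(H1)] The distance $W^t$ between two conjugate heat flows is non-decreasing in $t$, so $\rho$ is a metric. At each time $\nu^q_t$ has a \emph{centre}, that is, a point $z$ with $\int d_t^2(z,\cdot)\,d\nu^q_t\le H\tau$, where $H$ is universal. For any centre, $\nu^q_t(M\setminus B(z,t,r))\le Ce^{-r^2/C\tau}$.
\item[(H2)] $\int\scal\,d\nu^q_t\le 2/\tau$.
\item[(H3)] $\N_q$ is non-positive and non-increasing. If $\rho(q,q')^2\le\tau/2\le T/8$, then $|\N_q(\tau)-\N_{q'}(\tau)|\le C\rho(q,q')/\sqrt\tau$.
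\item[(H4)] The metric spaces $(M,\rho)$ are uniformly doubling.
\item[(H5)] For each $\Lambda$ there is $L$ with the following property. Let $z$ be a centre at time $t$, and let $t<t'\le t_*$ and $r^2\ge t_*-t$. If $|\riem|\le\Lambda r^{-2}$ on $B(z,t,Lr)\times[t,t']$, then every centre at time $t'$ lies in $B(z,t,Lr)$. At time $t_*$ the centre is $q$ itself.
\end{enumerate}
Property (H5) is the inclusion of $P^*$-neighbourhoods in ordinary parabolic neighbourhoods, \cite[Corollary 9.6]{Ba1}.

\subsection{Tangent flows}
A \emph{point $p$ at time $T$} is a limit $\nu^p$ of conjugate heat kernels based at points $(q_i,t_i)$ with $t_i\to T$. Properties (H1), (H2) and (H5) pass to the limit with $t_*=T$, and $\N_{q_i}(\tau)\to\N_p(\tau)$. The density is $\Theta(p)=\lim_{\tau\to0}e^{\N_p(\tau)}$, and $p$ is singular if $\Theta(p)<1$.

By \cite{Ba2,Ba3}, the parabolic blow-ups at $p$ subconverge to shrinking solitons of density $\Theta(p)$ with isolated orbifold singularities, smoothly on the regular part. These are the tangent flows. The densities of $\R^2\times\Sp^2$, $\R\times\Sp^3$ and $\Sp^4$ are $2/e\approx0.736$, $0.791$ and $0.812$, see \cite{CHI}.

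\begin{lemma}\label{lem:pinch}
Let $\eta_i\to0$. Suppose that points $q_i$, with arbitrary final times, satisfy
\[
\N_{q_i}(r_i^2/\eta_i)\ge\log0.7,\qquad \N_{q_i}(\eta_ir_i^2)-\N_{q_i}(r_i^2/\eta_i)\le\eta_i.
\]
Then the flows rescaled by $r_i$ and based at centres of $q_i$ subconverge smoothly, at negative times, to a smooth complete shrinking soliton of density $\lim e^{\N_{q_i}(r_i^2)}$. If points $q_i'$ satisfy the same assumptions and $r_i/2\le\rho(q_i,q_i')\le r_i$, then the soliton is $\R^4$, $\R\times\Sp^3$ or $\R^2\times\Sp^2$.
\end{lemma}

\begin{proof}
By \cite{Ba3} the limit is an orbifold soliton. An orbifold point would force its density to be at most $1/2$, so it is smooth. The points $q_i'$ give a second soliton potential. If the two potentials agreed, so would the two limiting heat flows, contradicting $\rho(q_i,q_i')\ge r_i/2$. Their difference is therefore a non-constant function with zero Hessian, and a line splits off. Three dimensional shrinking solitons are finite quotients of $\R^3$, $\Sp^3$ or $\R\times\Sp^2$, and non-trivial quotients have density at most $1/2$.
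\end{proof}

We also need the \emph{rigidity of cylinders} \cite{CM,LW}, in the form stated in \cite{BL}. A smooth complete shrinking soliton which is sufficiently close to a round cylinder, on a sufficiently large ball about a critical point of its potential, is that cylinder.

\begin{lemma}\label{lem:stab}
Suppose that the initial slices of a sequence of compact Ricci flows converge, in the pointed $C^{20}$ topology, to $\R^4$ or to a round cylinder. Then the flows converge in $C^{10}$, in the same coordinates, on every compact time interval on which they and the model flow are defined.
\end{lemma}

\begin{proof}
Pseudolocality \cite{P,Lu} and Shi's estimates give local bounds for a time depending only on the geometry of the model. Any limit is complete with bounded curvature, so it is the model flow by \cite{CZ}. Repeat this finitely many times.
\end{proof}

\subsection{Length content}
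For $Q\subset M$ let $\Len(Q)$ be the supremum of the outer Lebesgue measure of $f(Q)$, over all $1$-Lipschitz functions $f$ on $(M,g(t_*))$. Then $\Len$ is monotone and subadditive, and $\Len(Q)\le\diam_{g(t_*)}Q$. Since $M$ is connected,
\[
\Len(M)=\diam_{g(t_*)}M.
\]

\section{Holomorphic cylindrical charts}\label{sec:charts}

\subsection{Charts}
Let $(j,k)$ be $(2,2)$ or $(1,3)$. Let $g_S$ be the unit round metric on $\Sp^k$, and put $\bar g_\tau=dz^2+2(k-1)\tau g_S$ on $\R^j\times\Sp^k$.

Let $X$ be the complex space of symmetric $2$-tensors of class $H^{30}$ along one fibre $\{y\}\times\Sp^k$. We write its elements as
\[
h=(w,c,\sigma)=2(k-1)w\,g_S+c_{ab}\,dy^ady^b+\sigma.
\]
Here $w\in\C$, $c$ is a constant matrix, and $\sigma$ is orthogonal to the $O(k+1)$-invariant tensors. We use the maximum of the three norms, defining the norm of $\sigma$ by an eigenbasis of the Lichnerowicz Laplacian.

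Let $B_r$ denote the real ball in $\R^j$. For a small universal $\kappa>0$ put
\[
\Omega_r=\bigcup_{x\in B_r}\{z\in\C^j:\ |z-x|<\kappa(r-|x|)\}.
\]
These sets are convex, $\Omega_r=r\Omega_1$, and $\Omega_r+\Omega_{r'}=\Omega_{r+r'}$. The set $\Omega_r$ lies between the complex balls of radii $\kappa r$ and $r$.

\begin{definition}
A \emph{chart} of radius $d$ at time $t=t_*-\tau$ is an embedding $\Phi:B_d\times\Sp^k\to M$ with the following property. Write $\tau^{-1}\Phi^*g(t)=\bar g_1+h(z)$, with components taken in the variable $y=z/\sqrt\tau$. Then $h$ extends to a bounded holomorphic map $\Omega_d\to X$. We denote supremum norms on $\Omega_d$ by $\|\cdot\|$, and put
\[
R=d/\sqrt\tau,\qquad \eps=\|\sigma\|+R^{-1/8}.
\]
\end{definition}

We always assume that $R$ exceeds a large universal constant. In this section $t_*=T$ is allowed in everything that does not refer to $g(t_*)$.

\subsection{Evolving a chart}
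We use the modified Ricci--DeTurck equation
\begin{equation}\label{eq:rdt}
\partial_tg=-2\ric_g+L_Yg,\qquad Y=g^{ab}(\Gamma_{ab}-\bar\Gamma_{ab})+(t_*-t)^{-2}\nabla^S\pi_1(\operatorname{tr}_Sg).
\end{equation}
Here $\nabla^S$ and $\operatorname{tr}_S$ refer to $g_S$ on each fibre, and $\pi_1$ is the projection onto first spherical harmonics. The extra term is tangent to the spheres and vanishes on invariant metrics. So, just as in the DeTurck gauge, the coordinates $z^a$ solve the heat equation along the Ricci flow.

\begin{lemma}\label{lem:step}
There are $\kappa,\delta_0>0$, $C<\infty$, and maps $\mathbf A$, $N$, $E_\ell$ for $\ell\ge C$, with the following properties.
\begin{enumerate}
\item $\mathbf A(w,c,\sigma)=(2w,c,A\sigma)$ is linear, with $\|A\|\le2^{-1/4}$. The map $N$ is holomorphic on the $2\delta_0$-ball of $X$. It vanishes to second order at $0$, and vanishes on $\{\sigma=0\}$.
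\item $E_\ell$ is a holomorphic, $C/\ell$-Lipschitz map from the $\delta_0$-ball of $H^\infty(\Omega_{4\ell};X)$ to $X$. It satisfies $E_\ell[0]=0$ and takes invariant data to invariant tensors.
\item A chart with $\|h\|\le\delta_0$ and $R\ge 2C\ell$ continues to a family of embeddings of radius $d'=d-C\ell\sqrt\tau$, for times in $[t,t+\tau/2]$. They move points by at most $\sqrt\tau$, and pull the flow back to a solution of \eqref{eq:rdt} that is holomorphic on $\Omega_{d'}$. The last of them is a chart, with
\begin{equation}\label{eq:step}
h'(z)=\mathbf Ah(z)+N(h(z))+E_\ell[h(z+\sqrt\tau\,\cdot)]+O(e^{-\ell}).
\end{equation}
\item We have $\|\sigma'\|\le2^{-1/8}\|\sigma\|+Ce^{-\ell}$. For $\ell=R^{1/8}$ this gives
\begin{equation}\label{eq:crude}
|w'-2w|+|c'-c|\le C\eps,\qquad \|\sigma'\|\le2^{-1/8}\|\sigma\|+R^{-10}.
\end{equation}
At intermediate times, the invariant part of the metric is $O(\eps)$-close on each fibre to the cylinder evolving from $(w(z),c(z),0)$. The remaining part is $O(\|\sigma\|+R^{-10})$ in $C^{2,\alpha}$.
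\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$, and let $s\in[0,1/2]$ be the elapsed time.

\emph{Step 1: the equation on the whole cylinder.} Written for $g-\bar g_{1-s}$, equation \eqref{eq:rdt} is a quasilinear parabolic system with analytic nonlinearity. It is invariant under translations and under $O(k+1)$. Its linearization is the Lichnerowicz heat equation plus a term of first order.

By Schauder theory and the implicit function theorem, small complex data in $C^{2,\alpha}(\R^j\times\Sp^k)$ and small forcing terms in $C^\alpha$ give a unique small solution. It depends holomorphically on them, and on small perturbations of the coefficients.

The difference of two small solutions solves a linear system. Conjugating this system by $\exp(-2\sqrt{1+|y|^2})$ gives Schauder estimates for the difference in norms with this weight. If there is no forcing near $y=0$, interior estimates then bound its $X$-norm at $y=0$, $s=1/2$. We call this the weighted estimate.

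\emph{Step 2: the maps.} For data independent of $y$, let $\mathbf A+N$ be the solution map at $s=1/2$, renormalized to scale $\tau/2$, with $\mathbf A$ its linear part. Round cylinders evolve by $(w,c,0)\mapsto(2w,c,0)$.

An eigenmode of the Lichnerowicz Laplacian of $g_S$ with eigenvalue $\lambda$ and with $i$ spherical indices has norm proportional to $\tau^{\lambda/2(k-1)-i/2}$. Non-constant functions and $1$-forms have $\lambda\ge k$. Trace-free $2$-tensors have $\lambda\ge2k$, and multiples of $g_S$ by harmonics of degree at least two have $\lambda\ge2(k+1)$. In each of these cases the exponent is at least $1/4$. The only other non-invariant modes are multiples of $g_S$ by first harmonics. For them the extra term in \eqref{eq:rdt} raises the exponent from $\frac k{2(k-1)}-1$ by $4k(k-1)$. This proves (1).

Fix a cutoff $\chi$, equal to $1$ on $B_1$ and supported in $B_2$. Given $h\in H^\infty(\Omega_{4\ell};X)$, solve the equation with data $h(0)+\chi(y/\ell)(h(y)-h(0))$. Let $E_\ell[h]$ be the renormalized value at $(0,1/2)$, minus $(\mathbf A+N)(h(0))$. By the Cauchy estimates, these data differ from $h(0)$ by $O((1+|y|)\|h\|/\ell)$ locally in $C^{2,\alpha}$. The weighted estimate gives $\|E_\ell[h]\|\le C\|h\|/\ell$ on the $2\delta_0$-ball. Since $E_\ell$ is holomorphic, it is $C/\ell$-Lipschitz on the $\delta_0$-ball. This proves (2).

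\emph{Step 3: the gauge.} Let $\delta'>0$ be small. By Lemma \ref{lem:stab}, if $\delta_0$ is small and $K$ is large, then $\Phi^*g$ stays $\delta'$-close to $\bar g_{1-s}$ in $C^{10}$ over $B_{R-K}$. Cut it off outside $B_{R-2K}$ to obtain a family $\tilde g$ on the whole cylinder.

The system $\partial_s\Psi=d\Psi(Y(\Psi^*\tilde g))$, $\Psi_0=\mathrm{id}$, is parabolic near the identity. By the implicit function theorem it has a solution $C\delta'$-close to the identity in $C^{5,\alpha}$. Over $B_{R-3K}$ the embeddings $\Phi\circ\Psi_s$ pull the flow back to a solution of \eqref{eq:rdt}, which we write as $\bar g_{1-s}+h$. It has $h=O(\delta')$.

\emph{Step 4: holomorphic extension.} Multiply $h$ by a cutoff equal to $1$ on $B_{R-5K}$ and supported in $B_{R-4K}$. The result $\tilde h$ solves the equation on the whole cylinder, with a small forcing term supported outside $B_{R-5K}$. Choose $\psi$ with uniformly bounded derivatives and
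\[
(R-7K-|y|)_+\le\psi\le(R-6K-|y|)_+.
\]
For small $\lambda\in\R^j$ the function $\tilde h(y+\lambda\psi(y),s)$ solves the same system, with the same forcing term, but with $\partial_y$ replaced by $(I+\nabla\psi\otimes\lambda)^{-1}\partial_y$.

The coefficients and the initial data of this system are holomorphic in $\lambda\in\C^j$ for $|\lambda|<\kappa$. If $\kappa$ is small, Step 1 shows that the solution is holomorphic in $\lambda$ too. So $h(\cdot,s)$ extends to the complex ball of radius $\kappa\psi(y)$ about each real $y$. These extensions agree on overlaps, because the overlaps are convex and meet $\R^j$. Hence $h$ is holomorphic and $O(\delta')$ on $\Omega_{R-7K}$, and it solves the equation there.

\emph{Step 5: comparison.} For $z\in\Omega_{R-C\ell}$, the function $y\mapsto h(z+y,s)$ solves the equation on $B_{2\ell}$. On $B_\ell$ it has the same initial data as the solution used in Step 2. Cut off their difference near $\partial B_\ell$ and apply the weighted estimate. This gives \eqref{eq:step}.

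Statement (4) follows from (1)--(3), by comparing $h$ with its invariant part. The same comparisons apply at intermediate times.
\end{proof}

\begin{lemma}\label{lem:exist}
Fix $R$ and $\delta'>0$. Suppose that $\tau^{-1}g(t_*-2\tau)$ is sufficiently close to $\bar g_2$ on a sufficiently large ball about a point. Then about that point there is a chart at time $t_*-\tau$, of radius $R\sqrt\tau$, with $\|h\|\le\delta'$.
\end{lemma}

\begin{proof}
Repeat Steps 3 and 4 for $s\in[0,1]$, with the substitution $y+s\lambda\psi(y)$ and with $\psi$ adapted to the radius $R+7K$. The initial data no longer depend on $\lambda$. The equation acquires a first order term with coefficient bounded in terms of $R$. This affects only the constants in the linear theory, and so only the required smallness of the data.
\end{proof}

Fix a universal $\delta\ll\delta_0$, small enough for the finitely many requirements below. From now on we regard $h$ as a function of $\zeta=z/d\in\Omega_1$, unless we say otherwise.

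\subsection{Zooming}
Consider a chart with $\|h\|\le2\delta$. Let $x\in B_{1/3}$, $\vartheta\le1/100$ and $n\ge0$ satisfy $2^n\sup_{x+\Omega_{4\vartheta}}|w|\le\delta$. Restrict the chart to $x+\Omega_{4\vartheta}$ and apply Lemma \ref{lem:step} $n$ times. Then restrict to radius $\vartheta d$ about $x$. We call the result the \emph{zoom} at $x$ with ratio $\vartheta$. If $\eps$ is small in terms of $\vartheta$ and $n$, then \eqref{eq:crude} gives, for $\zeta\in\Omega_2$,
\begin{equation}\label{eq:zoom}
\begin{aligned}
w'(\zeta)&=2^nw(x+\vartheta\zeta)+O(\eps),& c'(\zeta)&=c(x+\vartheta\zeta)+O(\eps),\\
R'&=2^{n/2}\vartheta R,& \|\sigma'\|&\le2^{-n/8}\|\sigma\|+R^{-5}.
\end{aligned}
\end{equation}
The implied constants depend on $\vartheta$ and $n$.

The zoom is \emph{maximal} if $n$ is as large as allowed. It is \emph{normalized} if we finish with a linear change of $z$, within $C\delta$ of the identity, that makes $c'(0)=0$. This change at most doubles $\|\sigma'\|$ and $\osc c'$.

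Fix a cutoff $\chi_0$, equal to $1$ on $B_{3/4}$ and supported in $B_1$. We say that $q\in M$ \emph{lies over} $x$ if $\nu^q_t$ has a centre in $\Phi(B_{d/2}\times\Sp^k)$ and $x=\int\chi_0(\zeta)\zeta\,d\nu^q_t$. By (H1), the centres then have coordinate $x+O(1/R)$.

Suppose that $q$ lies over a point of $B(x,\vartheta/3)$, and zoom at $x$. By (H5) the centres move by $O(\sqrt\tau)$ in total. The coordinates solve the heat equation. So the average defining the position changes only through the region where the cutoffs are not constant, and by (H1) this region has exponentially small mass. Consequently, for $R$ large in terms of $\vartheta$ and $n$,
\begin{equation}\label{eq:pos}
\text{a zoom changes the position of $q$ by less than $R^{-3}d$.}
\end{equation}

\subsection{Two ways for a chart to end}

\begin{lemma}\label{lem:survive}
For every $\beta>0$ there are $\eps'>0$ and $C$ such that the following holds for charts with $\|h\|\le2\delta$ and $\eps\le\eps'$. Let $S\subset B_{2/5}$ be a convex set on which $|w|\ge\beta$.
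\begin{enumerate}
\item If $w<0$ on $S$, then no point lies over $S$.
\item If $w>0$ on $S$, then $\Phi(dS\times\Sp^k)$ has $g(t_*)$-diameter at most $Cd$. Every point lying over $S$ is within $g(t_*)$-distance $Cd$ of this set.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\eps\to0$, the metric $\tau^{-1}g(t)$ near any fibre over $S$ approaches a round cylinder that becomes extinct after time $1+w$. We apply Lemma \ref{lem:stab} and (H5).

If $w\le-\beta$, we can follow the centres until just before this extinction time. There $\tau\scal$ is arbitrarily large on a set of almost full mass, while the time left until $t_*$ is at least $\beta\tau$. As $\scal$ is bounded below, this contradicts (H2).

If $w\ge\beta$, the curvature is at most $C(\beta)/\tau$ near these fibres until time $t_*$. So lengths there grow by a bounded factor, and (H5) applies with $t'=t_*$.
\end{proof}

\begin{lemma}\label{lem:terminal}
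For every $\beta_*>0$ there is $\eps_*>0$, and for every $R_*$ there is then $\eta_*\in(0,1/100)$, with the following property. Call a chart \emph{terminal} if
\[
\|h\|\le2\delta,\qquad\eps\le\eps_*,\qquad R\le R_*,\qquad\sup\nolimits_{B_{1/2}}|w|\ge\beta_*.
\]
If $q$ lies over $B_{1/3}$ in a terminal chart and $\N_q(\tau/\eta_*)\ge\log0.7$, then
\[
\N_q(\eta_*\tau)\ge\N_q(\tau/\eta_*)+\eta_*.
\]
\end{lemma}

\begin{proof}
Otherwise, let $\eta_*\to0$. By Lemma \ref{lem:pinch} the charts converge to a region in a smooth complete soliton. The centres are at bounded distance from a minimum point of its potential. Since $\delta$ is small and $R$ is large, rigidity shows that the soliton is the round cylinder. (Closeness in higher norms follows from Shi's estimates by interpolation.) Its scalar curvature is the constant $k/2$. But in the chart, $\tau\scal=k/(2+2w)+O(\eps)$ over $B_{1/2}$. This is a contradiction if $\eps_*\ll\beta_*$.
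\end{proof}

\section{The order of a bubble-sheet singularity}\label{sec:order}

In this section $t_*=T$, $(j,k)=(2,2)$, and $p$ has a bubble-sheet tangent flow. A chart is \emph{centred} if a centre of $\nu^p$ lies on $\Phi(\{0\}\times\Sp^2)$. By Lemma \ref{lem:exist} there are centred charts with $\tau$, $\|h\|$ and $1/R$ arbitrarily small.

After one application of Lemma \ref{lem:step}, property (H5) lets us recentre by a translation of size $O(\sqrt\tau)$. The Cauchy estimates absorb the resulting error. So a centred chart with $\|h\|\le\delta$ has a centred \emph{successor} of radius $(1-R^{-1/2})d$, and \eqref{eq:crude} holds for it in the variable $z$.

For any chart put $J_m(x)=\max_{l\le m}|D^lw(x)|$.

\begin{definition}
The point $p$ has \emph{finite order} if, for some $m$ and some $\beta>0$, there is a sequence of centred charts with $\|h\|\le\delta$, $J_m(0)\ge\beta$, $\tau\to0$ and $\eps\to0$.
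\end{definition}

\begin{proposition}\label{prop:order}
Suppose that $p$ does not have finite order. Then there is a centred chart, with $R$ as large as we like, which has an infinite sequence of successors, suitably restricted, all with $\|h\|\le\delta$ and radius at least $d/2$.
\end{proposition}

Assume for the rest of the section that $p$ does not have finite order. Let $[w]_l$ be the supremum, on the complex unit ball, of the homogeneous part of $w$ of degree $l$. By assumption there are $t_1<T$ and $\eps_1>0$ such that
\begin{equation}\label{eq:low}
[w]_0+[w]_1+[w]_2\le\delta/10
\end{equation}
for all centred charts after time $t_1$ with $\|h\|\le\delta$ and $\eps\le\eps_1$. All charts below are at times after $t_1$.

\begin{lemma}\label{lem:small}
There are $\theta_0>0$ and $C$ such that every centred chart with $\|h\|\le\delta$ satisfies $|w(\zeta)|\le C\eps$ for $|\zeta|\le\theta_0$.
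\end{lemma}

\begin{proof}
For a large constant $K$ we prove the following by induction on $m\ge2$:
\begin{equation}\label{eq:Pm}
K^{m+2}\eps\le\delta\quad\Longrightarrow\quad[w]_l\le K^{l+1}\eps\ \text{ for all } l\le m.
\end{equation}
The constants $C$ below do not depend on $m$ or $K$.

First restrict the chart to a small fixed fraction of its radius and normalize $c(0)=0$. This multiplies $\eps$ by at most $C$, and $[w]_l$ by a factor between $C^{-l}$ and $C^l$. The new chart $h_0$ has
\[
\|c_0\|\le\delta/2,\qquad\sum_{l\ge1}[w_0]_l\le\delta/10.
\]
Let $\mu=5/2$ and $m'=3$ if $m=2$, and let $\mu=m'=m$ otherwise. Take successors $h_n$, restricted to the radii
\[
d_{n+1}=2^{-1/\mu}(1-R_n^{-1/2})d_n.
\]
As long as $\|h_n\|\le\delta$, the numbers $R_n$ grow geometrically, at a rate independent of $m$. Hence $\sum\eps_n\le C\eps$, $\|c_n\|\le\delta$, and $\frac12\le2^{n/\mu}d_n/d_0\le1$.

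Regard $u_n=\tau_nw_n$ as a function of $z$. By \eqref{eq:crude},
\begin{equation}\label{eq:un}
u_n=u_0+\sum_{i<n}f_i,\qquad|f_i|\le C\tau_i\eps_i\ \text{ on }\Omega_{d_{i+1}}.
\end{equation}
If $|f|\le1$ on $\Omega_1$, the part of $f$ of degree at least $m'$ is bounded by $(Cs)^{m'}$ on $\Omega_s$, for $s\le1$. Since $m'\ge\mu$, it follows that the part of $w_n$ of degree at least $m'$ is bounded by $\delta/10+C^{m'}\eps$.

The part of lower degree is at most $\delta/10$. For $m=2$ this is \eqref{eq:low}. For $m\ge3$ the induction hypothesis bounds it by $2K^m\eps_n\le CK^m\eps$. So $\|w_n\|\le\delta$ implies $\|w_n\|\le\delta/3$, and this implies $\|w_{n+1}\|\le\delta$. Therefore the sequence continues for all $n$, and $\eps_n\to0$.

Let $m=2$ and $l\le2$. On the ball $|z|\le d_0$, the degree $l$ part of $u_n$ is $O(\tau_n2^{2nl/5})$, which tends to zero. So \eqref{eq:un} gives $[w_0]_l\le C\sum_i2^{-i/5}\eps_i\le C\eps$.

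Let $m\ge3$. Then \eqref{eq:un} gives $[w_n]_m\ge2^{-m}([w_0]_m-C^m\eps)$ for all $n$. Since $p$ does not have finite order, $[w_0]_m\le C^m\eps$. This proves \eqref{eq:Pm} if $K$ is large.

The lemma is trivial if $K^4\eps>\delta$. Otherwise, take the largest $m$ allowed in \eqref{eq:Pm}, and put $\theta_0=\kappa/2K$. For $|\zeta|\le\theta_0$ the terms of degree at most $m$ contribute at most $2K\eps$. The others contribute at most $2\delta K^{-m-1}\le2K^2\eps$.
\end{proof}

Lemma \ref{lem:small} loses a fixed fraction of the radius, so it cannot be iterated. The next lemma makes the loss summable.

\begin{lemma}\label{lem:large}
There are $\delta_1,\gamma_0>0$ and $C$ such that every centred chart with $\|h\|+\eps\le\delta_1$ satisfies $|w|\le C\eps$ on $\Omega_{1-R^{-\gamma_0}}$.
\end{lemma}

\begin{proof}
Rescale so that $\tau=1$ and $d=R$, and use the variable $z$. Put
\[
\gamma=2^{-1/16},\qquad J=\lfloor R^{1/8}\rfloor,\qquad\ell_n=\gamma^{-n}R^{1/8},\qquad L=4R^{1/8},
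\]
and $f_n[h](z)=N(h(z))+E_{\ell_n}[h(z+2^{-n/2}\,\cdot)]$. By Lemma \ref{lem:step}, for maps of norm at most $\delta$,
\begin{equation}\label{eq:lip}
\|f_n[h]-f_n[\tilde h]\|\le C\delta\|\sigma-\tilde\sigma\|+C(\|\sigma\|+\|\tilde\sigma\|+\ell_n^{-1})\|h-\tilde h\|.
\end{equation}
Here the left side is taken on $\Omega_{r-L}$ and the right side on $\Omega_r$, for any $r>L$.

\emph{Step 1: an approximate orbit that stays small.} Consider the map which sends a sequence $(h_n)_{n\ge0}$ to the sequence with components
\[
-\sum_{i\ge n}2^{n-i-1}f_i^w,\qquad c+\sum_{i<n}f_i^c,\qquad A^n\sigma+\sum_{i<n}A^{n-1-i}f_i^\sigma.
\]
Here $f_i=f_i[h_i]$, and $c,\sigma$ are the data of the given chart. By \eqref{eq:lip}, on small sequences this map contracts the norm $\sup_n(\|c_n\|+\gamma^{-n}\|w_n\|+\gamma^{-n}\|\sigma_n\|)$ by a factor $1/2$, at the cost of reducing the radius by $L$.

Apply it $J$ times to the sequence $(0,c,A^n\sigma)$. On $\Omega_{R'}$, where $R'=R-(J+1)L$, we obtain a sequence $\bar h_n$ with $\bar c_0=c$, $\bar\sigma_0=\sigma$, and
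\[
\bar h_{n+1}=\mathbf A\bar h_n+f_n[\bar h_n]+O(2^{-J}),\qquad\|\bar w_n\|+\|\bar\sigma_n\|\le C\gamma^n\eps,\qquad\|\bar c_n\|\le C\delta_1.
\]
It remains to estimate $\omega=w-\bar w_0$. Put $m(r)=\max(\sup_{\Omega_r}|\omega|,2^{-J/4})$. This is small when $\delta_1$ is small.

\emph{Step 2: for $R^{1/2}\le r\le R/2$ we have $\sup_{\Omega_{\theta_0r/16}}|\omega|\le m(r)^{1.02}$.} Restrict the chart to radius $r$. Apply Lemma \ref{lem:step} repeatedly with the lengths $\ell_n$, without recentring. The resulting charts $h_n$ are defined on $\Omega_{r/2}$.

Let $v_n=h_n-\bar h_n$, so that $v_0=(\omega,0,0)$. By \eqref{eq:step} and \eqref{eq:lip},
\begin{equation}\label{eq:v}
v_{i+1}=\mathbf Av_i+g_i,\qquad\|g_i\|\le C\delta\|v_i\|+C2^{-J},
\end{equation}
with the same loss of domain. As $\delta$ is small, $\|v_n\|\le C2^{1.01n}m(r)$. Let $n$ be the largest integer for which this bound is at most $\delta/2$. Then $n\le J/4$ and $\|h_n\|\le\delta$.

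By Lemma \ref{lem:step}(4), $\eps_n\le C\gamma^n$. The centres of $\nu^p$ have moved by $O(1)$. After recentring, Lemma \ref{lem:small} therefore gives $|v_n^w|\le C\gamma^n$ on $\Omega_{\theta_0r/8}$.

We now go backwards. Put $\Lambda=2^{0.99}$ and
\[
S(s)=\max_{i\le n}\Lambda^{n-i}\sup\nolimits_{\Omega_s}\|v_i\|.
\]
Solve the $w$-component of \eqref{eq:v} backwards from $i=n$. Solve the other components forwards from $i=0$, where they vanish. Since $1<\Lambda<2$ and $\delta$ is small, for $s\le\theta_0r/8$ we get
\[
S(s-L)\le C\gamma^n+\tfrac12S(s)+C2^{n-J}.
\]
We have $S\le2^n$, $JL\ll r$ and $2^{n-J}\le\gamma^n$. So $J$ iterations give $S(\theta_0r/16)\le C\gamma^n$. On $\Omega_{\theta_0r/16}$ we conclude that
\[
|\omega|\le C(\gamma/\Lambda)^n\le Cm(r)^{1.04}\le m(r)^{1.02}.
\]

\emph{Step 3: propagation of smallness.} We can iterate Step 2 a number of times proportional to $\log R$. This gives $m(R^{1/2})\le\exp(-R^{\gamma_1})$ for some $\gamma_1>0$.

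Recall that $|\omega|\le1$ on $\Omega_{R'}$. The three circles theorem gives $|\omega|\le\exp(-R^{\gamma_1}/C\log R)$ on the complex ball of radius $\kappa R'/2$. Any point of $\Omega_{(1-\xi)R'}$ can be joined to this ball by a chain of $C\log(1/\xi)$ balls of comparable consecutive radii, each with its double contained in $\Omega_{R'}$. Applying the three circles theorem along the chain gives
\[
|\omega|\le\exp(-\xi^CR^{\gamma_1}/C\log R)\quad\text{on }\Omega_{(1-\xi)R'}.
\]
Take $\xi=\frac12R^{-\gamma_0}$ with $\gamma_0$ small. Then $|\omega|\le R^{-1/8}$ on the required domain, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:order}]
Start from a centred chart with $\|h\|+\eps\ll\delta_1$. Alternately restrict it as in Lemma \ref{lem:large} and pass to its successor. Then $R_n$ grows geometrically, $\sum\eps_n\le C\eps$, $\|w_{n+1}\|\le C\eps_n$ and $\|c_n\|\le\|c\|+C\eps$. So the procedure never stops. The radius is multiplied in total by $\prod(1-R_n^{-\gamma_0})(1-2R_n^{-1/2})\ge1/2$.
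\end{proof}

\section{Length estimates in charts of finite order}\label{sec:length}

Fix a final time $t_*<T$, a set $Q\subset M$ and a number $\tau_1>0$. All charts in this section have $\tau\le\tau_1$. Given a chart, let $Q[S]$ be the set of points of $Q$ lying over $S$. Put
\[
\TT=1+\sup\{\Len(Q[B_{1/3}])/d:\ \text{the chart is terminal}\}.
\]
The parameters $\beta_*$ and $R_*$ of Lemma \ref{lem:terminal} will be fixed in the cases $m\le2$ below. They are universal, and so is $\eta_*$. No constant in this section depends on $t_*$, $Q$ or $\tau_1$.

\subsection{Induction on the order}

\begin{proposition}\label{prop:length}
For every $m\ge0$ and $\beta>0$ there are $\eps',r>0$ and $C$ with the following property. If a chart has $\|h\|\le2\delta$, $\eps\le\eps'$, and $J_m(x)\ge\beta$ at some $x\in B_{1/3}$, then
\[
\Len(Q[B(x,r)])\le C\TT d.
\]
\end{proposition}

\begin{proof}
For $m=0$ this is Lemma \ref{lem:survive}. Let $m\ge1$, and assume the statement for $m-1$. By the case $m=0$ we may assume $|w(x)|\le\delta/4$.

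We choose constants in the order $\theta,\eta,\eta',\theta_1,\beta',1/R_m$. Each is small in terms of $m$ and the preceding ones, and $1/\theta$ is an integer.

\emph{Step 1: polynomial charts.} Let $\mathcal P_m$ be the space of real polynomials of degree at most $m$. Put
\[
\ee=\dist(w,\mathcal P_m)+\osc c,
\]
measured on $\Omega_1$. Choose $\beta_m>0$ so that, for $P\in\mathcal P_m$, the bound $\sup_{\Omega_4}|P|\ge\delta/4$ implies $\sup_{B_{1/4}}|P|\ge2\beta_m$. Set $\beta_*=\min(\beta_1,\beta_2)$.

Suppose that $J_m(x)\ge\beta$ and $|w(x)|\le\delta/4$. Consider the maximal zoom at $x$, normalized or not, with a small ratio $\vartheta$. Taylor's formula and \eqref{eq:zoom} give
\begin{equation}\label{eq:poly}
2^n\le C\vartheta^{-m}/\beta,\qquad\ee'\le C\vartheta\ee/\beta+O(\eps),\qquad\sup\nolimits_{B_{1/2}}|w'|\ge\beta_m.
\end{equation}

Let $\mathcal C$ be the class of charts with
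\[
\|h\|\le2\delta,\quad\sup\nolimits_{B_{1/2}}|w|\ge\beta_m,\quad\ee\le\eta',\quad\|\sigma\|\le1/R_m,\quad R\ge R_m.
\]
Let $F$ be the supremum of $\Len(Q[B_{1/8}])/d$ over the charts in $\mathcal C$ with $c(0)=0$. A chart has $\scal$ comparable to $1/\tau$, so $\tau$ is bounded below in terms of $t_*$. Hence $F<\infty$. By \eqref{eq:poly} and \eqref{eq:pos}, the proposition follows once we show $F\le C\TT$.

For a chart in $\mathcal C$, the function $J_m$ is bounded below on $B_{1/3}$ in terms of $m$. Suppose that $J_{m-1}(x)\le\vartheta^m$, where $\vartheta\in[\theta_1,2\theta]$. Then $2^n$ is comparable to $\vartheta^{-m}$, so the maximal zoom at $x$ satisfies
\begin{equation}\label{eq:contract}
\ee'\le\tfrac14\ee+O(\eps),\qquad\|\sigma'\|\le\tfrac14\|\sigma\|+2R^{-5},\qquad R'\simeq\vartheta^{1-m/2}R.
\end{equation}
In particular $R'\ge2R$ if $m\ge3$, and $R'\le R/2$ if $m=1$. In all cases $R'\ge\theta_1R$.

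When $m\le2$, call a chart in $\mathcal C$ \emph{exhausted} if $R<R_m/\theta_1$. We take $R_m$ so large that $\eps\le\eps_*$ in $\mathcal C$, and then $R_*\ge R_m/\theta_1$. Exhausted charts are thus terminal. When $m\ge3$, no chart is called exhausted. For a chart that is not exhausted, the zoom in \eqref{eq:contract} lies in $\mathcal C$ again, provided $\|c'\|\le2\delta$.

\emph{Step 2: inactive charts.} Call a chart in $\mathcal C$ \emph{active} if it is not exhausted, $j=2$, and
\begin{equation}\label{eq:active}
\|w-\alpha(v\cdot\zeta-b)^m\|\le\eta
\end{equation}
for some $\alpha\in\R$, some unit vector $v$, and some $|b|\le1$. We claim that every chart in $\mathcal C$ that is not active satisfies
\begin{equation}\label{eq:gain}
\Len(Q[B_{1/3}])\le(\theta_1F+C\TT)d.
\end{equation}

This is clear for exhausted charts. Otherwise $w$ is $\eta'$-close to a compact set of non-zero polynomials $P$. When $j=2$, none of these is a power of the form in \eqref{eq:active}.

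Suppose that such a $P$ vanishes to order $m$ at a point of $\bar B_{1/3}$. Then it is homogeneous about that point, and no directional derivative of $P$ vanishes identically. So the affine map $D^{m-1}P$ is injective. By compactness there is $c_0=c_0(\eta)>0$ such that, for small $\eta'$, one of the following holds on $B_{1/3}$:
\[
J_{m-1}\ge c_0,\qquad\text{or}\qquad|D^{m-1}w(x)-D^{m-1}w(x')|\ge c_0|x-x'|.
\]

For small $\beta'$, the set $\Sigma=\{x\in B_{1/3}:J_{m-1}(x)<\beta'\}$ therefore has diameter at most $\theta_1/20$. If $\Sigma$ is not empty, one normalized maximal zoom with ratio $\theta_1$ gives $\Len(Q[\Sigma])\le\theta_1Fd$. The induction hypothesis covers $B_{1/3}\setminus\Sigma$ by a bounded number of balls, each contributing at most $C\TT d$. This proves \eqref{eq:gain}.

\emph{Step 3: the tree of an active chart.} Take an active chart with $c(0)=0$ and radius $d_0$. Rotate it so that $v=e_1$. It will be the root of a tree of charts in $\mathcal C$, whose leaves are the nodes that are not active. Put $\Pi=[-\frac14,\frac14]\times[-\frac18,\frac18]$.

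For an active node, divide $[-\frac18,\frac18]$ into $1/\theta$ equal intervals $I$. Let $x_I$ be the point of the line $\{v\cdot\zeta=b\}$ whose second coordinate is the midpoint of $I$. Whenever $x_I\in B_{0.3}$, the maximal zoom at $x_I$ with ratio $\theta+8R^{-3}$ is a child of this node. We do not normalize these zooms. Note that $J_{m-1}(x_I)\le C\eta\le\theta^m$, so \eqref{eq:contract} applies.

Lemma \ref{lem:drift} below shows, by induction on the generation, that
\begin{equation}\label{eq:nodrift}
\|c\|\le\delta,\qquad|v-e_1|\le1/10,\qquad\sum R_i^{-3}\le\theta/100.
\end{equation}
The first bound holds at all nodes and the second at active nodes, for a suitable sign of $v$. The sum is over the ancestors of any node. So the construction can continue.

The tree is finite, because $\tau$ is bounded below. A node of generation $i$ has radius at most $2\theta^id_0$, and it has at most $1/\theta$ children. Hence
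\begin{equation}\label{eq:leaves}
\sum_{\text{leaves}}d\le2d_0.
\end{equation}

The two \emph{wings} of an active node are the convex sets
\[
S^\pm=\{\zeta\in B_{2/5}:\ \pm(v\cdot\zeta-b)\ge\theta/20\}.
\]
Since $\eta\ll\theta^m$, the function $|w|$ is bounded below on them, and Lemma \ref{lem:survive} applies.

Consider a point lying over $\Pi$ but not over a wing. It is within $\theta/10$ of some $x_I$ in the first coordinate and within $\theta/8$ in the second. By \eqref{eq:pos} and the choice of the ratio, it lies over $\Pi$ in the corresponding child. Thus each point of $Q[B_{1/8}]$ lies either over a wing of some node, or over $\Pi\subset B_{1/3}$ in some leaf.

For an active child, $w'$ is $C(\theta)\eta$-close to a multiple of $(v\cdot\zeta)^m$. So its wings contain the points $\pm e_1/5$. These correspond to points well inside the wings of the parent, and $w'$ and $w$ have the same sign there. The embeddings have moved by only $O(\sqrt\tau)\ll\theta d$. Hence the image in $M$ of each wing of the child meets the image of a wing of the parent with the same sign.

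We now sum the diameter bounds of Lemma \ref{lem:survive} along a branch. It follows that every point lying over a wing is within $g(t_*)$-distance $Cd_0$ of one of the two wings of the root. All such points together have length content at most $Cd_0$.

\emph{Step 4: conclusion.} Combining this with \eqref{eq:gain} and \eqref{eq:leaves} gives $F\le2\theta_1F+C\TT$. Since $F<\infty$ and $\theta_1\le1/4$, we obtain $F\le C\TT$.
\end{proof}

\subsection{The direction of a ridge}

\begin{lemma}\label{lemma-drift}\label{lem:drift}
In Step 3 above, suppose that \eqref{eq:nodrift} holds for all the ancestors of a node. Then it holds for that node.
\end{lemma}

\begin{proof}
Number the ancestors $0,\dots,I$, starting from the root. Let $z_*$ be the origin of the given node. Along the branch we have only translated the coordinates, so $z_*$ is a fixed point of one evolving coordinate system. It lies in $B_{1/3}$ in each ancestor. Constants in this proof may depend on $\theta$.

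At an active node, $\pm v$ is determined up to $C\eta$ by $D^mw(z_*)$. Moreover $\osc c\le\eta'$. So it suffices to bound $\sum R_i^{-3}$, and the total change of $c(z_*)$ and of this direction.

Suppose $m\ne2$. By \eqref{eq:contract}, the sequence $R_i$ increases or decreases at least geometrically, and so $\sum\eps_i\le CR_m^{-1/8}$. By \eqref{eq:zoom}, both $c(z_*)$ and $D^mw(z_*)/|D^mw(z_*)|$ change by $O(\eps_i)$ in generation $i$. The lemma follows in this case.

Now let $m=2$. Write the invariant part of the metric as $a_{ab}\,dz^adz^b+Vg_S$, so that $V=2\tau(1+w)$. Put $H=D_z^2V(z_*)$. At node $i$, $|H|$ is comparable to $R_i^{-2}$. By \eqref{eq:zoom}, $H$ changes by a relative amount $O(\eps_i)$ in one generation. Hence $R_l/R_i\le C(1.01)^{|i-l|}$ for all $i$ and $l$, and \eqref{eq:contract} gives
\begin{equation}\label{eq:errs}
\|\sigma_i\|\le C(2^{-i}/R_m+R_i^{-5}),\qquad\ee_i\le C(2^{-i}\eta'+R_i^{-1/8}).
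\end{equation}

Let $G_i=|Dw(z_*)|$ at node $i$. Then $G_I\le C\eta$, because $z_*$ lies on the line of node $I$. By \eqref{eq:zoom}, $G_i\le\frac14G_{i+1}+C\eps_i$. Therefore
\[
\ee_i+G_i+\eps_i\le C\gamma_i,\qquad\text{where}\quad\gamma_i=2^{i-I}\eta+2^{-i}\eta'+R_i^{-1/8}.
\]
Thus $C\gamma_i$ bounds the following $\zeta$-derivatives at $z_*$: the first, third and fourth derivatives of $w$, and the first two derivatives of $c$. By Lemma \ref{lem:step}(4) these bounds persist until the time of the next node.

For an invariant solution of \eqref{eq:rdt}, the warping function satisfies $(\partial_t-\Delta)\log V=-2/V$, and the coordinates solve the heat equation. In coordinates, and by the Bochner formula, this gives
\[
\partial_tV=a^{ab}\Big(V_{ab}-\frac{V_aV_b}V\Big)-2,\qquad
|\partial_ta|\le C\Big(|\partial^2a|+|\partial a|^2+\frac{|\partial V|^2}{V^2}\Big).
\]
For our solution these relations hold up to holomorphic errors, of size $O(\|\sigma_i\|+R_i^{-5})$ in the first and $\tau^{-1}$ times that in the second.

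Differentiate the first relation twice at $z_*$. Apart from the term $-2Ha^{-1}H/V$ and the error, each term contains one of the derivatives just bounded by $C\gamma_i$. Put $s=-\log\tau$ and $B=a^{-1}H$, evaluated at $z_*$. During generation $i$ we obtain
\begin{equation}\label{eq:riccati}
\frac{dB}{ds}=-\frac{2\tau}VB^2+O(\xi_i|B|),\qquad\frac{da}{ds}=O(\xi_i),\qquad\xi_i=\gamma_iR_i^{-2}+2^{-i}/R_m.
\end{equation}
Here $2\tau/V\in[1/2,2]$.

By \eqref{eq:active}, the matrix $B$ has a simple dominant eigenvalue $\lambda$ of constant sign, well separated from the other eigenvalue. Its size $\Lambda=|\lambda|$ is comparable to $R_i^{-2}$. Since $\gamma_i$ is small, \eqref{eq:riccati} gives, with one fixed choice of sign,
\[
\pm\frac d{ds}\log\Lambda\ge\tfrac14\Lambda-C2^{-i}/R_m.
\]
Multiply by $\Lambda^{1/16}$ and integrate. The left side integrates to at most $16\sup\Lambda^{1/16}$. Each generation has $s$-length between $\log2$ and $C$. Hence
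\[
\sum_iR_i^{-17/8}\le CR_m^{-1/8},\qquad\text{and so}\qquad\sum_i\xi_i\le CR_m^{-1/8}.
\]

The term $B^2$ commutes with $B$, so it does not turn the eigenvectors. By \eqref{eq:riccati}, the dominant eigendirection of $B$ and the matrix $a$ therefore change in total by at most $C\sum\xi_i$. At an active node this eigendirection agrees with $\pm v$ up to an error $C\eta$ and a universal multiple of $\delta$. This proves the lemma.
\end{proof}

\subsection{Necks}
When the base is one dimensional, no assumption on the order is needed.

\begin{proposition}\label{prop:neck}
Let $(j,k)=(1,3)$. There are $\eps''>0$ and $C$ such that every chart with $\|h\|+\eps\le\eps''$ satisfies $\Len(Q[B_{1/8}])\le C\TT d$.
\end{proposition}

\begin{proof}
Fix a large integer $N$, and put $\theta=4^{-N}$, $n=5N$ and $\eta=2^{-n}\delta$. We build a tree in which a node is a leaf exactly when $\|w\|>\eta$.

For any other node, divide $[-\frac18,\frac18]$ into $1/\theta$ equal intervals. Its children are the zooms at their midpoints, with ratio $\theta+8R^{-3}$ and with $n$ steps. By \eqref{eq:zoom}, $R'\ge\theta^{-1/4}R\ge2R$. So $\sum\eps_i\le C\eps''$ along every branch, and $\|c\|\le C\eps''$ throughout. Moreover,
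\[
\dist(w',\mathcal P_2)\le C\theta^{1/2}\dist(w,\mathcal P_2)+O(\eps).
\]
Hence $\dist(w,\mathcal P_2)\le C\eps''$ at every node.

If $\eps''\ll\eta$, then on each leaf $J_2$ is bounded below on $B_{1/3}$. So Proposition \ref{prop:length} with $m=2$ applies to the leaves. As before, the tree is finite and the radii of its leaves sum to at most $2d$. By \eqref{eq:pos}, each point of $Q[B_{1/8}]$ lies over $B_{1/8}$ in some leaf.
\end{proof}

\section{Proof of the diameter bound}\label{sec:proof}

\subsection{Points of high density}

\begin{proposition}\label{prop:soft}
For every $E_0>\log(2/e)$ there are $\eta>0$ and $C$ with the following property. If $\diam_\rho Q\le r$, $r^2/\eta\le T/4$, and $\N_q(r^2/\eta)\ge E_0$ for all $q\in Q$, then $\Len(Q)\le Cr$.
\end{proposition}

\begin{proof}
Take $\eta\le\eta_*$ small. For fixed $t_*$, let $G(E)$ be the supremum of $\Len(Q)/r$ over all $Q$ and $r$ as in the statement, with $E$ in place of $E_0$. This is finite, by (H5) at small scales, and it vanishes for $E>0$.

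We first bound the quantity $\TT$ of Section \ref{sec:length}. Suppose that $\N_q(\tau_1/\eta_*)\ge E\ge\log0.7$ on $Q$. In a terminal chart, the set $Q[B_{1/3}]$ has $\rho$-diameter at most $C\sqrt\tau$. By Lemma \ref{lem:terminal}, its points satisfy $\N_q(\eta_*\tau)\ge E+\eta_*$. Cover it, using (H4), by a bounded number of sets of diameter $\sqrt{\eta\eta_*\tau}$. This gives
\begin{equation}\label{eq:T}
\TT\le C(1+G(E+\eta_*)).
\end{equation}

Now let $E\ge E_0$, and let $Q,r$ be admissible for $G(E)$. Put
\[
Q'=\{q\in Q:\ \N_q(\eta r^2)<E+\eta\}.
\]
Covering $Q\setminus Q'$ by sets of diameter $\eta r$ gives $\Len(Q\setminus Q')\le CG(E+\eta)r$. If $\diam_\rho Q'\le r/2$, then $\Len(Q')\le G(E)r/2$.

Otherwise Lemma \ref{lem:pinch} applies to two points of $Q'$. The bubble-sheet is excluded, because $E_0>\log(2/e)$. So for small $\eta$, the flow at scale $r$ near the centres of $Q$ is as close as we like to $\R^4$ or to $\R\times\Sp^3$.

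In the first case, Lemma \ref{lem:stab} and (H5) give $\diam_{g(t_*)}Q\le Cr$. In the second, Lemma \ref{lem:exist} gives a chart at time $t_*-r^2$, of radius $Cr$, to which Proposition \ref{prop:neck} applies and in which all of $Q$ lies over $B_{1/8}$. By \eqref{eq:T} with $\tau_1=r^2$, we get $\Len(Q)\le C(1+G(E+\eta))r$.

In every case
\[
G(E)\le\tfrac12G(E)+C(1+G(E+\eta)).
\]
Downward induction on $E$ bounds $G(E_0)$ independently of $t_*$.
\end{proof}

\subsection{Compact and conical singularities}
For a point $p$ at time $T$ and for $(q,t_*)\in M\times[T/2,T)$, put
\[
s(q)=\inf\{r>\sqrt{T-t_*}:\ W^{T-r^2}(\nu^q,\nu^p)\le r\}.
\]

\begin{lemma}\label{lem:cone}
If $p$ satisfies (c), there are $c_0>0$ and $C$ such that $\Len(\{s\le c_0\})\le C$ for all $t_*$.
\end{lemma}

\begin{proof}
We claim that for some $c_0$, every $q$ with $s(q)\le c_0$ has a backward parabolic neighbourhood of size $c_0s(q)$ on which $|\riem|\le(c_0s(q))^{-2}$.

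Suppose not. Take a sequence of counterexamples $q_i$ with $s(q_i)\to0$, and rescale by $s(q_i)$ at $p$. A subsequence converges to a tangent flow, which has bounded curvature on compact intervals of negative time. The rescaled final times converge to some $t'\in[-1,0]$. By (H5), at each fixed time before $t'$ the centres of $q_i$ stay at bounded distance from those of $p$.

If $t'<0$, then (H5) places $q_i$ in a region of bounded curvature, which is a contradiction. So $t'=0$. Let $D(t)$ be the limiting distance between the centres at time $t<0$.

Suppose that $D(t)/\sqrt{|t|}$ is unbounded as $t\to0$. Then the soliton is asymptotically conical, and at some time the centres of $q_i$ lie in an almost Euclidean region much larger than $\sqrt{|t|}$. Lemma \ref{lem:stab} and (H5) again bound the curvature near $q_i$.

Suppose instead that $D(t)/\sqrt{|t|}$ is bounded. Then (H1) shows that the rescaled distance $W^{-1/4}(\nu^{q_i},\nu^p)$ tends to zero. This contradicts the definition of $s(q_i)$, and the claim follows.

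The set $\{r/2<s\le r\}$ has $\rho$-diameter at most $Cr$. By the claim, (H4) and (H5), it is covered by a bounded number of sets of $g(t_*)$-diameter at most $Cr$. Sum over $r=2^{-l}c_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that $\diam_{g(t_i)}M\to\infty$. Then $t_i\to T$. We use the final times $t_*=t_i$. By subadditivity of $\Len$, (H4) and a diagonal argument, there are points $q_i$ such that
\begin{equation}\label{eq:blow}
\Len(B_\rho(q_i,r))\to\infty\quad\text{for every }r>0.
\end{equation}
After passing to a subsequence, $(q_i,t_i)$ converges to a point $p$ at time $T$. We show that each possibility for $p$ contradicts \eqref{eq:blow}.

If $p$ satisfies (c), then $B_\rho(q_i,r)\subset\{s\le c_0\}$ for small $r$ and large $i$, and Lemma \ref{lem:cone} applies.

If $\Theta(p)>2/e$, which includes the case of a regular point, choose $E_0$ strictly between $\log(2/e)$ and $\log\Theta(p)$. By (H3), the assumptions of Proposition \ref{prop:soft} hold on $B_\rho(q_i,r)$ for small $r$ and large $i$.

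Finally, suppose that $p$ satisfies (a). There are two cases.

\emph{Case 1: $p$ does not have finite order.} Take the charts of Proposition \ref{prop:order}, the first of them at time $T-\tau$, and let $r=\sqrt\tau$. For large $i$, the points of $B_\rho(q_i,r)$ have centres within $C\sqrt\tau$ of the central fibre of the first chart.

Apply (H5) in each successive step, until time $t_i$. The displacements form a geometric series, so these points stay within $C\sqrt\tau\ll d$ of the central fibre. At time $t_i$ the metric in the chart is uniformly bi-Lipschitz to a product of a disc with a small sphere. Hence $\diam_{g(t_i)}B_\rho(q_i,r)\le Cd$.

\emph{Case 2: $p$ has finite order,} with constants $m$ and $\beta$. Put $E=\log(2/e)-\eta_*/2$, and choose $\tau_1$ with $\N_p(\tau_1/\eta_*)>E$. By (H3), for small $r$ and large $i$ we have $\N_q(\tau_1/\eta_*)\ge E$ on $Q=B_\rho(q_i,r)$. Since $E+\eta_*>\log(2/e)$, Proposition \ref{prop:soft} and \eqref{eq:T} bound $\TT$ independently of $i$.

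Now fix a centred chart with $\tau<\tau_1$, $\|h\|\le\delta$, $J_m(0)\ge\beta$, and $\eps$ very small in terms of $m$ and $\beta$. For large $i$ it is also a chart with respect to the final time $t_i$, with $\|h\|\le2\delta$ and $J_m(0)\ge\beta/2$. Decrease $r$ so that $r\le\sqrt\tau$. Then every point of $Q$ lies over $B(0,C/R)$, and Proposition \ref{prop:length} gives $\Len(Q)\le C\TT d$.

In both cases \eqref{eq:blow} fails. This completes the proof. \qed

\end{document}
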